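\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\del}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\begin{document}

\title{Kobayashi--Hitchin correspondence for coarsely stable bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition for a Hermitian metric on a holomorphic vector bundle to be mutually bounded with a Hermitian--Einstein metric. The K\"ahler manifold is arbitrary, and nothing is assumed about the curvature of the given metric. The condition is a slope inequality, with a boundary term, for families of local subbundles which agree up to a small error. We recover Mochizuki's theorem on analytically stable bundles, and treat bundles whose mean curvature is not integrable. The error may be any positive number, but an example shows that it cannot be zero.
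\end{abstract}

\section{Introduction}

Let $X$ be a connected K\"ahler manifold, and let $E$ be a holomorphic vector bundle of rank $r\geq2$ on $X$. For a Hermitian metric $h$ of $E$, we write $F(h)$ for the Chern curvature and $F(h)^\perp$ for its trace free part. We put
\[
K(h)=\sqrt{-1}\Lambda F(h)^\perp,\qquad
\Delta=\sqrt{-1}\Lambda\dbar\del=\tfrac12d^*d .
\]
The metric $h$ is Hermitian--Einstein if $K(h)=0$. A function $f$ is subharmonic if $\Delta f\leq0$.

For compact $X$, a Hermitian--Einstein metric exists exactly when $E$ is polystable. The existence is due to Narasimhan--Seshadri \cite{NS}, Donaldson \cite{D1} and Uhlenbeck--Yau \cite{UY}. For non-compact $X$, one prescribes the behaviour at infinity by a metric $h_0$, and asks for a solution mutually bounded with $h_0$. Simpson \cite{Si} introduced analytic stability for this problem, and solved it on a class of manifolds of finite volume. Mochizuki allowed infinite volume.

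\begin{thm}[{\cite[Theorem 1.2]{M}}]\label{thm:M}
Suppose that $X$ and a positive integrable function $\varphi$ on $X$ satisfy the following.
\begin{itemize}
\item[\rm(A1)] For each $B>0$ there is $A>0$ such that $\sup f\leq A(1+\int f\varphi)$ for every bounded $f\geq0$ with $\Delta f\leq B\varphi$ as a distribution.
\item[\rm(A2)] Bounded subharmonic functions on $X$ are harmonic.
\end{itemize}
If $|\Lambda F(h_0)|\leq B\varphi$ for some $B$ and $(E,h_0)$ is analytically stable, then there is a Hermitian--Einstein metric $h=h_0b$ such that {\rm(i)} $\det b=1$, {\rm(ii)} $b$ and $b^{-1}$ are bounded, {\rm(iii)} $\dbar b$ is $L^2$.
\end{thm}

C.~Zhang and X.~Zhang \cite{ZZ} extended this to Higgs bundles on Gauduchon manifolds under similar hypotheses. Wu and X.~Zhang \cite{WZ} treated open subsets of compact manifolds when $K(h_0)$ is bounded. They also proved converse statements, for instance on Zariski open subsets and on $\C$. J.~Zhang \cite{Zh} found an algebraic necessary and sufficient condition on certain complements of divisors. For results on particular geometries at infinity, see also \cite{JW,Ni,SE}. All these theorems restrict both $X$ and the curvature of $h_0$.

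In this paper we determine exactly when the conclusion of Theorem \ref{thm:M} holds, for arbitrary $X$ and $h_0$. Degrees of subsheaves need not exist in this generality, so we localize them. Let $V$ be a holomorphic subbundle over an open set $U$, and let $\mu(V,h_0)$ be the Chern--Weil integrand of $\deg V-\frac{\operatorname{rank}V}{r}\deg E$. If $h_0$ is mutually bounded with a Hermitian--Einstein metric, then
\begin{equation}\label{eq:naive}
\int\rho\,\mu(V,h_0)\leq C\int|\Delta\rho|
\qquad\text{for all }0\leq\rho\in C_c^\infty(U),
\end{equation}
with $C$ independent of $U$ and $V$. We call $(E,h_0)$ \emph{$(\eps,C)$-stable} if the corresponding inequality holds for all finite families of local subbundles which agree up to $\eps$ on overlaps (Definition \ref{df:stable}). For $\eps=0$ this is \eqref{eq:naive}, and for $\eps=1$ all families are allowed.

\begin{thm}[Theorem \ref{thm:main}, Proposition \ref{prop:L2}]\label{thm:intro}
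Let $X$ be any connected K\"ahler manifold, and let $h_0$ be any Hermitian metric of $E$. The following are equivalent.
\begin{itemize}
\item[\rm(a)] $E$ has a Hermitian--Einstein metric mutually bounded with $h_0$.
\item[\rm(b)] $(E,h_0)$ is $(1,C)$-stable for some $C$.
\item[\rm(c)] $(E,h_0)$ is $(\eps,C)$-stable for some $0<\eps\leq1$ and some $C$.
\end{itemize}
Under {\rm(c)}, there is a Hermitian--Einstein metric $h_0b$ with $\det b=1$ such that, in the operator norm,
\begin{equation}\label{eq:bound}
\|\log b\|\leq 2rC+(r-1)\log(2/\eps).
\end{equation}
A Hermitian--Einstein metric with properties {\rm(i)--(iii)} exists if and only if {\rm(c)} holds and there is $A$ such that
\begin{equation}\label{eq:energy}
\Bigl|\int\Tr(\xi K(h_0))\Bigr|\leq A\bigl(\|\dbar\xi\|_{L^2}+\sup|\xi|\bigr)
\end{equation}
for all compactly supported smooth self-adjoint endomorphisms $\xi$.
\end{thm}

We refer to (c) as \emph{coarse stability}. The hypotheses of Theorem \ref{thm:M} imply it (Proposition \ref{prop:analytic}), and \eqref{eq:energy} is clear when $K(h_0)$ is integrable. Thus Theorem \ref{thm:intro} contains Theorem \ref{thm:M}. Coarse stability can also be verified when $K(h_0)$ is not integrable. We do so for asymptotically stable families of bundles parametrized by any K\"ahler manifold of infinite volume (Theorem \ref{thm:family}).

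One would like to take $\eps=0$, so that only actual subsheaves over open sets occur. This is impossible, even on the manifolds of Theorem \ref{thm:M}.

\begin{thm}[\S\ref{ss:counter}]\label{thm:counter}
There are a Riemann surface $X$ satisfying {\rm(A1)} and {\rm(A2)} for some $\varphi$, and an analytically stable bundle $(E,h_0)$ of rank $2$ on $X$ with $\int|F(h_0)|<\infty$, such that the following holds. The inequality \eqref{eq:naive} is true with $C=1$ for all $U$ and $V$, but no Hermitian--Einstein metric is mutually bounded with $h_0$.
\end{thm}

As in \cite{M,Ni}, we solve Donaldson's Dirichlet problem on an exhaustion of $X$. The new point is the $C^0$-bound. We obtain it by maximizing a function over the Grassmannians of each fibre and applying the maximum principle, so that no constant depending on $X$ appears. Three older ideas enter. Testing a metric by subharmonicity along holomorphic sections comes from Coifman--Semmes \cite{CS} and Slodkowski \cite{Sl}. The use of the Hahn--Banach theorem is in the manner of Sullivan \cite{Su} and Harvey--Lawson \cite{HL}. Lemma \ref{lem:thin} is modelled on the uniqueness of the subobject at a vertex of a canonical polygon \cite{Gr}.

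The analogous problem of finding a harmonic map at bounded distance from a given map was studied by Benoist--Hulin \cite{BH}. Riestenberg--Smillie \cite{RS} gave a sufficient stability condition for it, under geometric bounds on the domain and the map. We do not consider Higgs fields here.

\section{Kobayashi--Hitchin correspondence for coarsely stable bundles}

\subsection{Notation}

We work equivariantly, as in \cite{M}. A compact Lie group $G$ acts holomorphically and isometrically on $X$ and on $(E,h_0)$. If $X$ is compact, we take $G$ trivial. In the introduction, $G$ is trivial.

We put $K_0=K(h_0)$. Norms refer to $h_0$ unless indicated. For endomorphisms, $|\cdot|$ is the Hilbert--Schmidt norm and $\|\cdot\|$ is the operator norm. For subspaces $W,W'\subset E_x$ of the same dimension, we set
\[
d(W,W')=\|\pi_W-\pi_{W'}\|\leq1,
\]
where $\pi_W$ is the $h_0$-orthogonal projection. This is the sine of the largest principal angle between $W$ and $W'$.

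Let $V$ be a holomorphic subbundle of rank $k$ over an open set, with $h$-orthogonal projection $\pi_{V,h}$. We put
\[
\mu(V,h)=\sqrt{-1}\Lambda\Bigl(\Tr F(h|_V)-\frac kr\Tr F(h)\Bigr)
=\Tr(\pi_{V,h}K(h))-|\dbar\pi_{V,h}|_h^2 .
\]
The second equality is the Chern--Weil formula. When $K_0$ is integrable, analytic stability means that $\int\mu(V,h_0)<0$ for every $G$-invariant saturated subsheaf $V\subset E$ with $0<\operatorname{rank}V<r$. The integral is taken where $V$ is a subbundle.

Differential inequalities are understood in the sense of distributions. We use the following standard fact. If $\nu$ is smooth, the supremum of countably many uniformly bounded solutions of $\Delta f\leq\nu$ is again a solution.

\subsection{Coarse stability condition}

Let $0<k<r$. A \emph{chain} of rank $k$ is a finite family $T=(U_j,V_j,\rho_j)_j$. Here $U_j\subset X$ is open, $V_j\subset E|_{U_j}$ is a holomorphic subbundle of rank $k$, and $0\leq\rho_j\in C_c^\infty(U_j)$. Its \emph{degree} and \emph{boundary mass} are
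\[
\deg T=\sum_j\int\rho_j\,\mu(V_j,h_0),\qquad
\bd T=\sup_{(u_j)}\sum_j\int u_j\,\Delta\rho_j .
\]
The supremum is over real functions $u_j\in L^\infty(U_j)$ such that, almost everywhere,
\begin{equation}\label{eq:lip}
|u_j|\leq1,\qquad |u_i-u_j|\leq d(V_i,V_j)\quad\text{on }U_i\cap U_j .
\end{equation}
Put $\rho=\sum\rho_j$. Taking $u_j=\operatorname{sign}\Delta\rho$, we see that $\bd T\geq\|\Delta\rho\|_{L^1}$. Equality holds if the $V_j$ are restrictions of one subbundle.

\begin{df}\label{df:stable}
A chain is \emph{$\eps$-thin} if $d(gV_i(x),V_j(gx))\leq\eps$ whenever $g\in G$, $x\in U_i$ and $gx\in U_j$. For $0\leq\eps\leq1$ and $C>0$, we say that $(E,h_0)$ is \emph{$(\eps,C)$-stable} if
\[
\deg T\leq C\bd T
\]
for all $\eps$-thin chains of all ranks $0<k<r$. It is \emph{coarsely stable} if this holds for some $\eps>0$ and some $C$.
\end{df}

Every chain is $1$-thin. Decomposable bundles are not excluded. On a compact manifold, Theorem \ref{thm:intro} identifies coarse stability with polystability.

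\subsection{Hermitian--Einstein metrics}\label{ss:HE}

Let $h$ be a Hermitian--Einstein metric. After a conformal change we may assume $\det h=\det h_0$. This change preserves mutual boundedness with $h_0$. For $W\subset E_x$, put
\[
\psi_h(W)=\log\frac{\det(h_0|_W)}{\det(h|_W)},\qquad \psi_h(0)=0 .
\]
For any local holomorphic subbundle $V$, we have
\begin{equation}\label{eq:psi}
\Delta\psi_h(V)=\mu(V,h_0)-\mu(V,h)=\mu(V,h_0)+|\dbar\pi_{V,h}|_h^2 .
\end{equation}

\begin{lem}\label{lem:nec}
If $h$ and $h_0$ are mutually bounded, then $(E,h_0)$ is $(1,C)$-stable for some $C$.
\end{lem}

\begin{proof}
In $h_0$-orthonormal bases, $h$ ranges over a compact set of positive definite matrices. Hence there is $C$ such that $|\psi_h|\leq C$ and $|\psi_h(W)-\psi_h(W')|\leq Cd(W,W')$ in every fibre. For any chain, the functions $\psi_h(V_j)/C$ therefore satisfy \eqref{eq:lip}. By \eqref{eq:psi},
\[
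\deg T\leq\sum_j\int\psi_h(V_j)\Delta\rho_j\leq C\bd T .\qedhere
\]
\end{proof}

\subsection{Statements}

\begin{thm}\label{thm:main}
Suppose that $(E,h_0)$ is $(\eps,C)$-stable with $\eps>0$. Then $E$ has a $G$-invariant Hermitian--Einstein metric $h=h_0b$ which satisfies $\det b=1$ and \eqref{eq:bound}.
\end{thm}

The proof is given in \S\ref{ss:C0}--\ref{ss:proof}. With Lemma \ref{lem:nec}, it yields the equivalence in Theorem \ref{thm:intro}.

\begin{prop}\label{prop:L2}
If \eqref{eq:energy} holds, the metric in Theorem \ref{thm:main} can be chosen with $\dbar b\in L^2$. Conversely, \eqref{eq:energy} holds if some Hermitian--Einstein metric has properties {\rm(i)--(iii)}.
\end{prop}

This is proved in \S\ref{ss:proof}. The next statement is proved in \S\ref{ss:analytic}, without using Theorem \ref{thm:M}.

\begin{prop}\label{prop:analytic}
Suppose that a positive integrable function $\varphi$ satisfies {\rm(A1)}, and that $|K_0|\leq B\varphi$. If $(E,h_0)$ is analytically stable, then it is coarsely stable.
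\end{prop}

\subsection{Review of the Dirichlet problem}

A \emph{regular domain} is a $G$-invariant relatively compact open set with smooth boundary, each of whose components has non-empty boundary. A non-compact $X$ is exhausted by regular domains \cite[\S2.7]{M}.

\begin{prop}[{Donaldson \cite{D2}; see \cite[\S2.5]{M}}]\label{prop:dir}
On the closure of a regular domain $\Omega$ there is a unique Hermitian--Einstein metric $h$ with $\det h=\det h_0$ and $h|_{\del\Omega}=h_0|_{\del\Omega}$. It is smooth up to the boundary and $G$-invariant.
\end{prop}

\begin{prop}\label{prop:cpt}
Let $h_0b_i$ be Hermitian--Einstein metrics over an open set, with $\det b_i=1$ and with $\log b_i$ uniformly bounded. Then a subsequence converges in $C^\infty$ on compact subsets.
\end{prop}

This follows from the interior $C^1$-estimate and elliptic regularity. See \cite[\S2.8]{M}, and \cite[\S3]{ZZ} for the purely local form of the estimate.

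We also recall from \cite[Lemma 3.1]{Si} that a Hermitian--Einstein metric $h_0b$ with $\det b=1$ satisfies
\begin{equation}\label{eq:trace}
\Delta\Tr b=-\Tr(bK_0)-|(\dbar b)b^{-1/2}|^2 .
\end{equation}

\subsection{The $C^0$-bound}\label{ss:C0}

\begin{prop}\label{prop:C0}
Suppose that $(E,h_0)$ is $(\eps,C)$-stable with $\eps>0$. Then the metric $h=h_0b$ of Proposition \ref{prop:dir} satisfies \eqref{eq:bound} on $\Omega$.
\end{prop}

\subsubsection{Almost maximizing subspaces}

Fix $\eta>0$, and put $D=2C+2\eta$ and $L=D+\log(2/\eps)$. For $x\in\overline\Omega$ and a subspace $W\subset E_x$ of dimension $0\leq k\leq r$, we set
\[
\Phi(W)=\psi_h(W)-Lk(r-k),\qquad m(x)=\max_{W\subset E_x}\Phi(W).
\]
The maximum is over subspaces of all dimensions. The functions $\Phi$ and $m$ are continuous and $G$-invariant, and $m=0$ on $\del\Omega$.

Let $\lambda_1\geq\dots\geq\lambda_r$ be the eigenvalues of $-\log b(x)$, with an $h_0$-orthonormal eigenbasis $e_1,\dots,e_r$. Put $\sigma_k=\lambda_1+\dots+\lambda_k$, so that $\sigma_0=\sigma_r=0$. If $\sum_Iw_Ie_I$ is an $h_0$-unit vector spanning $\bigwedge^kW$, then
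\begin{equation}\label{eq:plucker}
e^{-\psi_h(W)}=\sum_{|I|=k}|w_I|^2\exp\Bigl(-\sum_{i\in I}\lambda_i\Bigr).
\end{equation}
In particular, $\sigma_k$ is the maximum of $\psi_h$ in dimension $k$. It is attained at $W_0=\langle e_1,\dots,e_k\rangle$.

\begin{lem}\label{lem:thin}
Let $W,W'\subset E_x$ have the same dimension. If $\Phi(W)$ and $\Phi(W')$ are larger than $m(x)-D$, then $d(W,W')\leq\eps$.
\end{lem}

\begin{proof}
We may assume that the dimension $k$ satisfies $0<k<r$. Put $\tau_l=\sigma_l-Ll(r-l)\leq m(x)$ and $s=m(x)-\tau_k$. Then $0\leq s<D$, and
\[
\gamma:=\lambda_k-\lambda_{k+1}=2\tau_k-\tau_{k-1}-\tau_{k+1}+2L\geq2L-2s .
\]
We also have $\sigma_k-\psi_h(W)=\tau_k-\Phi(W)<D-s$.

Let $I_0=\{1,\dots,k\}$. The number $|w_{I_0}|$ is the product of the cosines of the principal angles between $W$ and $W_0$. For $I\neq I_0$ we have $\sum_{i\in I}\lambda_i\leq\sigma_k-\gamma$. Hence \eqref{eq:plucker} gives
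\[
d(W,W_0)^2\leq1-|w_{I_0}|^2\leq e^{\sigma_k-\psi_h(W)-\gamma}\leq e^{2D-2L}=\eps^2/4 .
\]
The same holds for $W'$.
\end{proof}

\subsubsection{Duality}

\begin{lem}\label{lem:dual}
Let $V_a\subset E|_{U_a}$ be countably many holomorphic subbundles of rank $k$. Suppose that $\deg T\leq C\bd T$ for every chain formed from finitely many of them. Then there are $u_a\in L^\infty(U_a)$ such that
\begin{equation}\label{eq:dual}
|u_a|\leq C,\qquad |u_a-u_{a'}|\leq Cd(V_a,V_{a'})\ \text{ on }U_a\cap U_{a'},\qquad \Delta u_a\geq\mu(V_a,h_0).
\end{equation}
\end{lem}

\begin{proof}
First suppose that the family is finite. The tuples satisfying the first two conditions form a convex weak-$*$ compact set $\mathcal B\subset\prod L^\infty(U_a)$. Its image under
\[
(u_a)\longmapsto\bigl(\Delta u_a-\mu(V_a,h_0)\bigr)
\]
is convex and compact in $\prod\mathcal D'(U_a)$ with the weak topology.

Suppose that the image misses the closed convex cone of tuples of non-negative distributions. By the Hahn--Banach theorem, there are test functions $\rho_a$ with
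\[
\sup_{\mathcal B}\sum_a\int\bigl(u_a\Delta\rho_a-\rho_a\mu(V_a,h_0)\bigr)
<\inf_{\nu_a\geq0}\sum_a\langle\nu_a,\rho_a\rangle .
\]
The right hand side is finite. So $\rho_a\geq0$, and the infimum is $0$. The resulting chain has $C\bd T<\deg T$, a contradiction.

For a countable family, solve the problem for the first $n$ members, and take a diagonal weak-$*$ limit. All conditions in \eqref{eq:dual} pass to the limit.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop:C0}}

Let $n\geq1$ and $x\in\Omega$. Choose a holomorphic frame near $x$ in which the matrix of $h$ has vanishing first derivatives at $x$. Call a subbundle \emph{constant} if it is constant in this frame. For such a subbundle $V$, the form $\dbar\pi_{V,h}$ vanishes at $x$. Since Grassmannians are compact, there is a ball $U\subset\Omega$ around $x$ on which every constant subbundle satisfies
\begin{equation}\label{eq:ball}
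|\dbar\pi_{V,h}|_h^2\leq1/n,\qquad \operatorname{osc}_U\bigl(\Phi(V)-m\bigr)<\eta .
\end{equation}
For each $n$, fix a countable cover $\mathcal U_n$ of $\Omega$ by such framed balls.

Call a constant subbundle over $U$ \emph{admissible} if $\Phi(V)>m-D$ throughout $U$. The ranks $0$ and $r$ are allowed. For each $n$ and each $U\in\mathcal U_n$, choose a countable dense subset of the admissible subbundles. We say that its members are \emph{attached} to $U$. Let $(U_a,V_a)$ be the resulting countable family, for all $n$ together. By \eqref{eq:ball}, it has the following property.
\begin{itemize}
\item[$(*)$] If $y\in U$, $W\subset E_y$ and $\Phi(W)\geq m(y)-2C$, then $W$ is a limit of subspaces $V_a(y)$ with $V_a$ attached to $U$.
\end{itemize}

By Lemma \ref{lem:thin} and the $G$-invariance of $\Phi$, all chains formed from the $V_a$ are $\eps$-thin. Applying Lemma \ref{lem:dual} in each rank $0<k<r$, we obtain functions $u_a$. In ranks $0$ and $r$ we put $u_a=0$, and \eqref{eq:dual} still holds. We discard a null set, outside which the first two conditions of \eqref{eq:dual} hold for all indices. Put
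\[
f_a=\Phi(V_a)-u_a,\qquad f(y)=\sup_{a:\,y\in U_a}f_a(y),\qquad
f_U=\sup_{V_a\text{ attached to }U}f_a .
\]
Clearly $f\leq m+C$. Applying $(*)$ to a maximizer of $\Phi$, we get $f_U\geq m-C$ on $U$.

We claim that $f=f_U$ on $U$. Let $y\in U\cap U_{a'}$. If $\Phi(V_{a'}(y))<m(y)-2C$, then $f_{a'}(y)<m(y)-C\leq f_U(y)$. Otherwise $(*)$ applies to $V_{a'}(y)$. By the second condition in \eqref{eq:dual}, $f_{a'}(y)$ is then a limit of values $f_a(y)$ with $V_a$ attached to $U$. This proves the claim.

If $V_a$ is attached to $U\in\mathcal U_n$, then \eqref{eq:psi}, \eqref{eq:dual} and \eqref{eq:ball} give $\Delta f_a\leq1/n$. Hence $\Delta f=\Delta f_U\leq1/n$ on $U$. Each $\mathcal U_n$ covers $\Omega$, and $f$ does not depend on $n$. Therefore $\Delta f\leq0$ on $\Omega$.

We have $f\leq m+C$, where $m$ is continuous and vanishes on $\del\Omega$. The maximum principle gives $f\leq C$. Since $f\geq m-C$, we obtain $m\leq2C$. In particular,
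\[
\lambda_1=\sigma_1\leq2C+(r-1)L,\qquad-\lambda_r=\sigma_{r-1}\leq2C+(r-1)L .
\]
Letting $\eta\to0$, we obtain \eqref{eq:bound}. \qed

\subsection{Proofs of Theorem \ref{thm:main} and Proposition \ref{prop:L2}}\label{ss:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $X$ is non-compact. Take an exhaustion by regular domains $\Omega_i$, and let $h_0b_i$ be the solutions of the Dirichlet problems. By Propositions \ref{prop:C0} and \ref{prop:cpt}, a subsequence converges to the required metric.

Suppose that $X$ is compact, and fix $x\in X$. The restriction to $X\setminus\{x\}$ is $(\eps,C)$-stable, so we obtain a solution $h$ there. On a small closed ball $U$ around $x$, solve the Dirichlet problem with boundary value $h$ and determinant $\det h_0$. Call the solution $h'$. The function $\Tr(h'^{-1}h)-r$ is non-negative and bounded, and it vanishes on $\del U$. It is subharmonic off $x$, by \eqref{eq:trace} with $h'$ in place of $h_0$. Since a point is removable for bounded subharmonic functions, it is zero. Thus $h=h'$ on $U\setminus\{x\}$, and $h$ extends smoothly.
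\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:L2}]
For the first claim we may assume that $X$ is non-compact. We have $\Tr b_i\geq r$, with equality on $\del\Omega_i$. So $\int_{\Omega_i}\Delta\Tr b_i\geq0$. By \eqref{eq:trace} and $\Tr K_0=0$,
\[
\int_{\Omega_i}|(\dbar b_i)b_i^{-1/2}|^2\leq-\int_{\Omega_i}\Tr\bigl((b_i-1)K_0\bigr).
\]
The extension of $b_i-1$ by zero is Lipschitz with compact support, so \eqref{eq:energy} applies to it by approximation. Together with \eqref{eq:bound}, this gives $\|\dbar b_i\|_{L^2}^2\leq A'(1+\|\dbar b_i\|_{L^2})$, with $A'$ independent of $i$. Hence $\dbar b\in L^2$.

Conversely, (i)--(iii) give $K_0=-\sqrt{-1}\Lambda\dbar(b^{-1}\del_{h_0}b)$ with $b^{-1}\del_{h_0}b\in L^2$. Integration by parts yields \eqref{eq:energy}.
\end{proof}

\subsection{Destabilizing sequences}

To verify coarse stability in practice, we replace a thin chain by one endomorphism which is almost a holomorphic projection.

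\subsubsection{Averaging a thin chain}

An \emph{$n$-pair} $(\rho,p)$ consists of $0\leq\rho\in C_c^\infty(X)$ and a smooth self-adjoint endomorphism $p$, defined near $\supp\rho$, such that
\[
0\leq p\leq1,\qquad\|p^2-p\|\leq1/n,\qquad\Tr p=k
\]
for some integer $0<k<r$. We put
\[
Q_n(\rho,p)=\int\rho\bigl(|\dbar p|^2+n|(1-p)\dbar p|^2\bigr).
\]

\begin{prop}\label{prop:pairs}
If $(E,h_0)$ is not coarsely stable, then for every $n\geq1$ there is an $n$-pair $(\rho,p)$ with
\begin{equation}\label{eq:destab}
Q_n(\rho,p)+n\|\Delta\rho\|_{L^1}<\int\rho\Bigl(\Tr(pK_0)+\frac1n|K_0|\Bigr).
\end{equation}
Moreover, $\|gp(x)g^{-1}-p(gx)\|\leq1/n$ whenever $g\in G$ and $\rho(x)\rho(gx)>0$.
\end{prop}

\begin{proof}
Let $\nabla$ be the Chern connection of $h_0$. In this proof, $c$ denotes constants depending only on $r$ and $\dim X$.

The projection $\pi$ onto a holomorphic subbundle satisfies $(1-\pi)\dbar\pi=0$ and $\pi\del_{h_0}\pi=0$. At the centre of normal coordinates, put $P=\sum\nabla_a\nabla_{\bar a}\pi$ and $P'=\sum\nabla_{\bar a}\nabla_a\pi$. Differentiating the two identities, we bound $(1-\pi)P$ and $\pi P'$ by $c|\dbar\pi|^2$. Also $|P-P'|=|[K_0,\pi]|$. Hence
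\begin{equation}\label{eq:pi}
|\nabla^*\nabla\pi|\leq c\bigl(|\dbar\pi|^2+|K_0|\bigr).
\end{equation}

Let $0<\eps\leq1/n$, and take an $\eps$-thin chain $T$ with $\deg T>n\bd T$. Put
\[
\pi_j=\pi_{V_j},\qquad\rho=\sum\rho_j,\qquad\mathcal E=\sum\int\rho_j|\dbar\pi_j|^2,\qquad I=\int\rho|K_0| .
\]
The Chern--Weil formula gives
\begin{equation}\label{eq:viol}
\mathcal E+n\bd T<\sum\int\rho_j\Tr(\pi_jK_0)\leq cI .
\end{equation}
In particular, $I>0$.

Take a partition of unity $(\theta_j)$ on $\bigcup U_j$ subordinate to $(U_j)$. For $\delta>0$, put
\[
q=\sum\theta_j\pi_j,\qquad p=\frac{\delta q+\sum\rho_j\pi_j}{\delta+\rho},\qquad\xi_j=\pi_j-p .
\]
At each point, $p$ is a convex combination of the $\pi_j$ defined there. So $\|\xi_j\|\leq\eps$, the pair $(\rho,p)$ is an $n$-pair, and the assertion about $G$ holds.

Note that $\sum\rho_j\xi_j=\delta(p-q)$, and that $p-q$ is supported in $\supp\rho$. Multiply the identity
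$|\nabla\xi_j|^2=-\Delta|\xi_j|^2+\langle\nabla^*\nabla\xi_j,\xi_j\rangle$
by $\rho_j$, integrate, and sum. We obtain
\[
\sum\int\rho_j|\nabla\xi_j|^2
=-\sum\int|\xi_j|^2\Delta\rho_j
+\sum\int\rho_j\langle\nabla^*\nabla\pi_j,\xi_j\rangle
-\delta\int\langle\nabla p,\nabla(p-q)\rangle .
\]
The functions $-|\xi_j|^2/(2r\eps)$ satisfy \eqref{eq:lip}, so the first term is at most $2r\eps\bd T$. The second is at most $c\eps(\mathcal E+I)$ by \eqref{eq:pi}. The third is at most $\frac\delta4\int_{\supp\rho}|\nabla q|^2$. For small $\delta$, \eqref{eq:viol} therefore gives
\[
\sum\int\rho_j|\nabla\xi_j|^2\leq c\eps I .
\]

On $U_j$ we have $\dbar p=\dbar\pi_j-\dbar\xi_j$ and $(1-p)\dbar p=\xi_j\dbar\pi_j-(1-p)\dbar\xi_j$. It follows that
\[
\int\rho|\dbar p|^2\leq\mathcal E+c\sqrt\eps\,I,\qquad
\int\rho|(1-p)\dbar p|^2\leq c\eps I .
\]
Also $\sum\int\rho_j\Tr(\pi_jK_0)\leq\int\rho\Tr(pK_0)+c\eps I$. Inserting these in \eqref{eq:viol}, we find
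\[
Q_n(\rho,p)+n\|\Delta\rho\|_{L^1}<\int\rho\Tr(pK_0)+c(\sqrt\eps+n\eps)I .
\]
It remains to choose $\eps$ with $c(\sqrt\eps+n\eps)\leq1/n$.
\end{proof}

\subsubsection{Limits}

\begin{lem}\label{lem:weights}
Let $0\leq\rho_n\in C_c^\infty(X)$ satisfy $\|\Delta\rho_n\|_{L^1}\to0$. Then a subsequence converges almost everywhere to a constant $\ell\in[0,\infty]$. If $\ell<\infty$, it converges in $W^{1,1}_{\rm loc}$.
\end{lem}

\begin{proof}
For $\chi_n=\rho_n/(1+\rho_n)$, we have
\[
\int|d\chi_n|^2\leq\int\langle d\chi_n,d\rho_n\rangle=2\int\chi_n\Delta\rho_n\longrightarrow0 .
\]
The first claim follows from local Poincar\'e inequalities and the connectedness of $X$.

On a coordinate ball, write $\rho_n$ as the sum of the harmonic function with the same boundary values and the Green potential of $\Delta\rho_n$. The potential tends to $0$ in $W^{1,1}$. The harmonic part is non-negative and tends to $\ell$ in measure. If $\ell<\infty$, Harnack's inequality shows that it converges locally in $C^1$.
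\end{proof}

We use the regularity theorem of Uhlenbeck--Yau \cite[\S7]{UY}; see also \cite[Proposition 5.8]{Si}. It says that a $W^{1,2}_{\rm loc}$ orthogonal projection $\pi$ with $(1-\pi)\dbar\pi=0$ is almost everywhere the projection onto a saturated coherent subsheaf.

\begin{lem}\label{lem:limit}
Let $\dbar_n$ be holomorphic structures on a Hermitian bundle over a K\"ahler manifold, converging locally uniformly to a holomorphic structure $\dbar$. Let $(\rho_n,p_n)$ be $n$-pairs with $\rho_n\to1$ in $W^{1,1}_{\rm loc}$. Suppose that $Q_n(\rho_n,p_n)$, formed with $\dbar_n$, is bounded. Then, along a subsequence, $p_n$ converges almost everywhere to the projection $\pi$ onto a saturated subsheaf of rank $0<k<r$, and
\[
\int|\dbar\pi|^2\leq\liminf Q_n(\rho_n,p_n).
\]
\end{lem}

\begin{proof}
Since $p_n$ is self-adjoint, $\dbar_np_n$ controls its full covariant derivative. So $\rho_np_n$ is bounded in $W^{1,1}_{\rm loc}$. Passing to a subsequence, we may assume that $\Tr p_n=k$ is fixed, and that $\rho_n\to1$ and $\rho_np_n\to\pi$ almost everywhere and in $L^1_{\rm loc}$. Then $p_n\to\pi$ almost everywhere, and $\pi$ is an orthogonal projection of rank $k$.

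We may also assume that $\beta_n=\rho_n^{1/2}\dbar_np_n$ converges weakly in $L^2$ to some $\beta$. We have $\rho_n^{1/2}\to1$ in $L^2_{\rm loc}$, and
\[
\dbar_n(\rho_np_n)=(\dbar\rho_n)p_n+\rho_n^{1/2}\beta_n .
\]
Hence $\dbar\pi=\beta$, which gives the inequality. Finally, $(1-p_n)\beta_n\to0$ in $L^2$, and the $p_n$ are uniformly bounded. Thus $(1-\pi)\dbar\pi=0$, and the regularity theorem applies.
\end{proof}

\subsection{Proof of Proposition \ref{prop:analytic}}\label{ss:analytic}

Suppose that $(E,h_0)$ is not coarsely stable, and take $(\rho_n,p_n)$ from Proposition \ref{prop:pairs}. Let $A$ correspond to $B$ in (A1). Put
\[
\eta=\min\Bigl\{\frac1{2A},\frac12\int\varphi\Bigr\},\qquad
s_n=\inf\Bigl\{s>0:\int_{\{\rho_n>s\}}\varphi\leq\eta\Bigr\}.
\]

Let $s>s_n$ be a regular value of $\rho_n$, and put $\Omega=\{\rho_n>s\}\neq X$. Solve $\Delta f=|K_0|$ on $\Omega$ with zero boundary values. Then $f\geq0$, and its extension by zero satisfies $\Delta f\leq B\varphi$ on $X$. By (A1), $\sup f\leq A(1+\eta\sup f)$, so $f\leq2A$. Green's formula gives
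\[
\int_\Omega(\rho_n-s)|K_0|=\int_\Omega f\Delta\rho_n\leq2A\|\Delta\rho_n\|_{L^1}.
\]
Letting $s\downarrow s_n$, we obtain
\begin{equation}\label{eq:tail}
\int(\rho_n-s_n)_+|K_0|\leq2A\|\Delta\rho_n\|_{L^1}.
\end{equation}

By \eqref{eq:destab} and \eqref{eq:tail},
\[
n\|\Delta\rho_n\|_{L^1}<(\sqrt r+1)\bigl(s_n\|K_0\|_{L^1}+2A\|\Delta\rho_n\|_{L^1}\bigr).
\]
Hence $s_n>0$ for large $n$. We rescale $\rho_n$ so that $s_n=1$, and then $\|\Delta\rho_n\|_{L^1}\to0$.

Pass to a subsequence with limit $\ell$ as in Lemma \ref{lem:weights}. The integral $\int_{\{\rho_n>s\}}\varphi$ tends to $0$ if $s>\ell$, and to $\int\varphi>\eta$ if $s<\ell$. Since $s_n=1$, we have $\ell=1$. By \eqref{eq:tail} and dominated convergence, $\int|\rho_n-1||K_0|\to0$.

In particular, the right hand side of \eqref{eq:destab} is bounded, and Lemma \ref{lem:limit} gives a saturated subsheaf $V$ with projection $\pi$. It is $G$-invariant by the last assertion of Proposition \ref{prop:pairs}. In the limit, \eqref{eq:destab} becomes
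\[
\int|\dbar\pi|^2\leq\int\Tr(\pi K_0).
\]
Thus $\int\mu(V,h_0)\geq0$, contrary to analytic stability. \qed

\section{Examples}

In this section $G$ is trivial.

\subsection{Coverings}

\begin{prop}
Let $\varpi:\widetilde X\to X$ be any covering, with the pulled-back K\"ahler metric. If $\varpi^*h_0$ is mutually bounded with a Hermitian--Einstein metric $\widetilde h$, then $h_0$ is mutually bounded with a Hermitian--Einstein metric of $E$.
\end{prop}

\begin{proof}
Normalize $\det\widetilde h=\varpi^*\det h_0$. For $W\subset E_x$, let $u(W)$ be the infimum of $\psi_{\widetilde h}$ over the countably many lifts of $W$. Then $u$ is bounded, and uniformly Lipschitz in each fibre. By \eqref{eq:psi}, $\Delta u(V)\geq\mu(V,h_0)$ for every local holomorphic subbundle $V$. The proof of Lemma \ref{lem:nec}, with $u$ in place of $\psi_h$, shows that $(E,h_0)$ is $(1,C)$-stable. Now apply Theorem \ref{thm:main}.
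\end{proof}

\subsection{Families of stable bundles}

Let $X=Z\times Y$ be a product of connected K\"ahler manifolds, with $Y$ compact. Write $Y_z=\{z\}\times Y$ and $\Lambda=\Lambda_Z+\Lambda_Y$. The notation $z\to\infty$ means that $z$ leaves every compact subset of $Z$.

\begin{thm}\label{thm:family}
Suppose that $Z$ has infinite volume, and that the following hold.
\begin{itemize}
\item $\sup_{Y_z}|\Lambda_ZF(h_0)^\perp|\to0$ as $z\to\infty$.
\item Every sequence $z_n\to\infty$ has a subsequence along which $(E,h_0)|_{Y_{z_n}}$ converges to a stable bundle on $Y$. Here convergence means $C^1$-convergence of the $\dbar$-operators after unitary identifications.
\end{itemize}
Then $h_0$ is mutually bounded with a Hermitian--Einstein metric.
\end{thm}

For asymptotically cylindrical manifolds and exponential convergence to one stable bundle, compare S\'a Earp \cite{SE} and Jacob--Walpuski \cite{JW}. Here $Z$ is arbitrary, the limit need not be unique, and no rate is assumed.

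\begin{proof}
The hypotheses imply that $K_0$ is bounded. We first show that there is $A$ with
\begin{equation}\label{eq:fibregrad}
\|d_Y\rho\|_{L^1}\leq A\|\Delta\rho\|_{L^1}\qquad(\rho\in C_c^\infty(X)).
\end{equation}
The minimal heat semigroup of $X$ is $P_t=P_t^Z\otimes P_t^Y$. The first factor is an $L^1$-contraction. Since $Y$ is compact, $d_YP_t^Y$ has $L^1$-operator norm $O(t^{-1/2}e^{-\lambda t})$ for some $\lambda>0$. Apply $d_Y$ to $\rho=P_s\rho+\int_0^sP_t\Delta\rho\,dt$, and let $s\to\infty$. This gives \eqref{eq:fibregrad}.

Next, we claim that there are an integer $l$ and a compact set $Z_0$ such that, for $z\notin Z_0$, every $l$-pair on $Y_z$ satisfies
\begin{equation}\label{eq:fibre}
\int_{Y_z}\rho\Bigl(\Tr(pK_0)+\frac1l\Bigr)\leq Q_l(\rho,p)+l\int_{Y_z}|d_Y\rho| .
\end{equation}
Here $Q_l$ is formed on $Y_z$. Otherwise there are counterexamples $(\rho_l,p_l)$ over points $z_l\to\infty$. Normalize $\rho_l$ to have mean $1$. The left hand sides are bounded. So $Q_l(\rho_l,p_l)$ is bounded, and $\rho_l\to1$ in $W^{1,1}(Y)$. Along a subsequence, the bundles converge to a stable bundle, and $K_0|_{Y_{z_l}}$ converges uniformly to its trace free mean curvature $K_\infty$. Lemma \ref{lem:limit} gives a proper subsheaf of the limit with $\int|\dbar\pi|^2\leq\int\Tr(\pi K_\infty)$. This contradicts stability, and the claim follows.

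Suppose now that $(E,h_0)$ is not coarsely stable, and take $(\rho_n,p_n)$ from Proposition \ref{prop:pairs}. Put $X_0=Z_0\times Y$. For $n\geq l$, integrate \eqref{eq:fibre} over $Z\setminus Z_0$, and use \eqref{eq:destab} and \eqref{eq:fibregrad}. We get
\[
\frac1l\int_{X\setminus X_0}\rho_n+(n-lA)\|\Delta\rho_n\|_{L^1}
<c\int_{X_0}\rho_n+\frac cn\int_X\rho_n ,
\]
with $c$ independent of $n$. For large $n$ we may thus normalize $\int_{X_0}\rho_n=1$. Then $\int_X\rho_n$ is bounded and $\|\Delta\rho_n\|_{L^1}\to0$.

Since the volume is infinite, Fatou's lemma shows that the constant $\ell$ in Lemma \ref{lem:weights} is $0$. So a subsequence tends to $0$ in $L^1(X_0)$, contradicting the normalization. Hence Theorem \ref{thm:main} applies.
\end{proof}

For example, take a bundle on $\mathbb P^1\times Y$ which is stable on every fibre, with any metric. Pull it back to $\C\times Y$ by $w\mapsto\cos\sqrt w$. The spherical derivative of this map is $O(|w|^{-1/2})$, so Theorem \ref{thm:family} applies to the resulting transcendental family.

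\subsection{Subsheaves do not suffice}\label{ss:counter}

We prove Theorem \ref{thm:counter}. The letters $c,c_0$ denote positive constants independent of the parameters $t,\tau,j$ below, and of the subbundles considered.

\subsubsection{Preliminary on a curve of genus two}

Let $Y$ be a compact Riemann surface of genus $2$ and area $1$. Choose holomorphic $1$-forms $\alpha_1,\alpha_2$ with $\int\overline\alpha_a\wedge\alpha_b=\sqrt{-1}\delta_{ab}$. Fix disjoint closed coordinate discs $D',D''$. Choose smooth functions $f_a$ such that $\gamma_a=\overline\alpha_a-df_a$ vanishes on $D'\cup D''$.

Define the endomorphism $N$ of $\C^2$ by $Ne_1=0$ and $Ne_2=e_1$. For small $t>0$, put
\[
A_t=t^2(\gamma_1N-\overline\gamma_1N^*)+t^3(\gamma_2N^*-\overline\gamma_2N).
\]
Let $E_t$ be $Y\times\C^2$ with the standard metric and the holomorphic structure $\dbar_t=\dbar+A_t^{0,1}$. Its Chern connection is $d+A_t$. Since $dA_t=0$, the curvature is trace free and $O(t^4)$. We also have
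\begin{equation}\label{eq:periods}
\int A_t\wedge\alpha_1=\sqrt{-1}t^2N,\qquad\int A_t\wedge\alpha_2=\sqrt{-1}t^3N^* .
\end{equation}

\begin{lem}\label{lem:gap}
There is $c_0>0$ such that the following holds for all small $t$. Let $\pi$ be the projection onto a holomorphic line subbundle of $E_t$ over an open set $U$. Then every Lipschitz function $f\geq0$ with compact support in $U$ satisfies
\[
\int\bigl(|df|^2+f^2|\dbar_t\pi|^2\bigr)\geq c_0t^3\int f^2 .
\]
\end{lem}

\begin{proof}
Otherwise there is a sequence $t\to0$ with $\int f^2=1$ and left hand side $o(t^3)$. Put $P=f\pi$ and $R=f(1-\pi)$, extended by zero. Then $\|dP\|_{L^2}$ and $\|dR\|_{L^2}$ are $o(t^{3/2})$. By the Poincar\'e inequality, $P$ and $R$ differ from their means $P_0,R_0$ by $o(t^{3/2})$ in $L^2$. Likewise $f\to1$ in $L^2$. Along a subsequence, $P_0\to\pi_0$ and $R_0\to1-\pi_0$ for a projection $\pi_0$ of rank one.

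Holomorphicity gives $R(\dbar P+A_t^{0,1}P)=0$. Hence, by Stokes' formula,
\[
\int RA_tP\wedge\alpha_a=-\int(R-R_0)\,dP\wedge\alpha_a=o(t^3).
\]
The left hand side equals $R_0(\int A_t\wedge\alpha_a)P_0+o(t^{7/2})$. By \eqref{eq:periods}, we get $(1-\pi_0)N\pi_0=(1-\pi_0)N^*\pi_0=0$. This is impossible, since $N$ and $N^*$ have no common invariant line.
\end{proof}

\subsubsection{Construction}

Fix a small $\tau>0$, and put $t_j=2^{-|j|}\tau$ for $j\in\mathbb Z$. Points of $Y$ have capacity zero. So there are smooth functions $\chi_j:Y\to[0,1]$ which vanish near the centres of $D'$ and $D''$, equal $1$ outside the concentric discs of half radius, and satisfy
\[
\|d\chi_j\|_{L^2}\leq t_j^3 .
\]
Remove from $Y$ two small concentric open discs whose closures miss $\supp\chi_j$, and call the result $Y_j$.

Sew the boundary circle of $Y_j$ in $D''$ to that of $Y_{j+1}$ in $D'$, by a map $z\mapsto\text{const}/z$. This gives a Riemann surface $X$. We give it a conformal metric equal to that of $Y$ on each $\supp\chi_j$. The forms $A_{t_j}$ vanish near the seams. Hence they define a Hermitian holomorphic bundle $(E,h_0)$ on $X$. On $Y_j$, we have $|K_0|\leq ct_j^4$, and $K_0$ is supported in the copy $S_j$ of $\overline{Y\setminus(D'\cup D'')}$. In particular, $F(h_0)$ is integrable.

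Saturated subsheaves on a Riemann surface are subbundles. For a global line subbundle, Lemma \ref{lem:gap} with $f=\chi_j$ gives
\[
\int_{Y_j}|\dbar_E\pi|^2\geq c_0t_j^3-t_j^6>\int_{Y_j}|K_0| .
\]
Thus $(E,h_0)$ is analytically stable.

We check (A1) and (A2). Using $\chi_{\pm j}$ at the two outer necks of $\bigcup_{|i|\leq j}Y_i$, we obtain cut-off functions which tend to $1$ and whose Dirichlet integrals tend to $0$. So $X$ is parabolic, and bounded subharmonic functions are constant \cite{Gri}. This gives (A2).

Fix a closed disc $D_0\subset X$. Let $\varphi=\sum a_l\theta_l$, where $(\theta_l)$ is a partition of unity with compact supports. Each $\theta_l$ has a bounded Green potential on $X\setminus D_0$. We can therefore choose $a_l>0$ so that $\varphi$ is integrable and its potential $w$ on $X\setminus D_0$ is at most $1$. Let $f\geq0$ be bounded with $\Delta f\leq B\varphi$. Then $f-Bw$ is bounded and subharmonic off $D_0$. By parabolicity, $\sup_Xf$ is at most $B$ plus the supremum of $f$ on a fixed slightly larger disc. The local mean value inequality on that disc now gives (A1).

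\subsubsection{The inequality for local subbundles}

Let $V\subset E|_U$ be a holomorphic line subbundle, and let $0\leq\rho\in C_c^\infty(U)$. Put $e=|\dbar_E\pi_V|^2$. Choose a regular domain $\Omega$ with $\supp\rho\subset\Omega\Subset U$, and solve
\[
(\Delta+e)v_j=1_{Y_j}|K_0|\quad\text{on }\Omega,\qquad v_j=0\quad\text{on }\del\Omega .
\]
Then $v_j\geq0$, and its extension by zero satisfies $\Delta v_j\leq1_{Y_j}|K_0|$ on $X$. So its maximum $M_j$ is attained on $S_j$. The mean value inequality on a fixed neighbourhood of $S_j$ gives
\[
M_j\leq c\bigl(\|\chi_jv_j\|_{L^2}+t_j^4\bigr).
\]
Testing the equation with $v_j$, we get $\int(|dv_j|^2+ev_j^2)\leq ct_j^4M_j$. Lemma \ref{lem:gap}, applied to $\chi_jv_j$, then yields
\[
t_j^3\|\chi_jv_j\|_{L^2}^2\leq c\bigl(t_j^4M_j+t_j^6M_j^2\bigr).
\]
Hence $M_j^2\leq c(t_jM_j+t_j^3M_j^2+t_j^8)$, and so $M_j\leq ct_j$.

Only finitely many $v_j$ are non-zero. If $\tau$ is small, their sum $v$ satisfies $0\leq v\leq1$. On $\Omega$ we thus have
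\[
\mu(V,h_0)\leq|K_0|-e\leq|K_0|-ev=\Delta v .
\]
Therefore $\int\rho\,\mu(V,h_0)\leq\int v\Delta\rho\leq\int|\Delta\rho|$. This is \eqref{eq:naive} with $C=1$.

\subsubsection{Non-existence}

Suppose that a Hermitian--Einstein metric $h$ is mutually bounded with $h_0$. We may assume $\det h=\det h_0$. Then $h$ is flat, because $\dim X=1$ and $\Tr F(h_0)=0$.

We work on $Y_j$, with $t=t_j$. The sections $s_a=e_a+t^2(f_1N-\overline f_1N^*)e_a$ satisfy
\[
\dbar_Es_1=O(t^3),\qquad\dbar_Es_2=t^2\overline\alpha_1s_1+O(t^3).
\]
The section $\sigma=\chi_js_1$ has compact support. By flatness,
\[
\|\del_h\sigma\|_{L^2(h)}=\|\dbar_E\sigma\|_{L^2(h)}=O(t^3).
\]
We take $h$ linear in the first variable. Stokes' formula gives
\[
0=\int\dbar\bigl(h(s_2,\sigma)\bigr)\wedge\alpha_1
=t^2\int\chi_j|s_1|_h^2\,\overline\alpha_1\wedge\alpha_1+O(t^3).
\]
By mutual boundedness, the error term is uniform in $j$, and the absolute value of the last integral has a positive lower bound independent of $j$. Letting $j\to\infty$, we reach a contradiction. This completes the proof of Theorem \ref{thm:counter}. \qed

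\end{document}
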